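\documentclass[12pt]{article}
\usepackage{amsthm,geometry,amssymb,amsmath,enumerate,float,tikz,cite,setspace}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ts}{{\rm ts}}

\title{The $O(\log n)$-Approximation for Tree Spanners is Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\onehalfspace

\begin{abstract}
The tree stretch $\ts(G)$ of a connected unweighted graph $G$ is the least $t$ for which $G$ has a tree $t$-spanner, that is, a spanning tree $T$ with $d_T(u,v)\leq t\cdot d_G(u,v)$ for all vertices $u$ and $v$. Emek and Peleg (SIAM Journal on Computing 38 (2008) 1761-1781) approximate $\ts(G)$ in polynomial time within a factor of $O(\log n)$, where $n$ is the order of $G$. We prove that no polynomial time algorithm achieves a factor of $o(\log n)$ unless ${\rm FPT}={\rm W[1]}$. The previous hardness bound was $2-\epsilon$. Under the Exponential Time Hypothesis, we also prove that a factor of $\epsilon\log n$ requires time $n^{2^{\Omega(1/\epsilon)}}$.
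\end{abstract}

\section{Introduction}

We determine the order of the best polynomial time approximation factor for the {\it minimum max-stretch spanning tree problem}, which asks for a tree $t$-spanner with smallest $t$ in a given unweighted graph of order $n$. Emek and Peleg \cite{empe} achieved the factor $O(\log n)$, and Dragan and K\"ohler \cite{drko} gave a second algorithm with this guarantee, based on tree breadth. Bendele and Rautenbach \cite{bera} strengthened the conclusion: if the input has a tree $t$-spanner, then their spanning tree preserves all distances up to an additive error of $O(t\log n)$. We show that the logarithm common to these three results cannot be avoided unless ${\rm FPT}={\rm W[1]}$, even if one only wants to estimate the optimal stretch.

Cai and Corneil \cite{caco} proved that deciding the existence of a tree $t$-spanner is NP-complete for every $t\geq 4$, and Chan et al.~\cite{chan} recently settled the case $t=3$. Peleg and Reshef \cite{pere} showed that it is NP-hard to approximate the optimal stretch within a factor below $(1+\sqrt{5})/2$. This was later raised to $2-\epsilon$, cf.~\cite{ga,liwu}, which is the strongest published bound known to us. The work closest to ours is due to Papoutsakis \cite{pa}. He excluded the factor $(\log n)^{1-\epsilon}$, unless 3-SAT has a quasi-polynomial algorithm, for the variant in which the tree must induce a connected graph on every ball around a prescribed vertex. As he points out, his argument does not apply to arbitrary spanning trees.

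Some of our ingredients have well known precedents. Recursively attaching graphs at pairs of vertices in order to force a long cycle appears in \cite{krlemuprwa,pa}. Selecting objects through the gaps of a path is an idea of Slivkins \cite{sl}, and confining one of two disjoint paths by a length constraint goes back at least to Eilam-Tzoreff \cite{ei}. Our use of hash functions follows Marx \cite{ma} and Karthik and Livni-Navon \cite{kali}. What is new is a planar construction that enforces many constraints with a number of attachment points independent of the input size, together with a recursion over several scales that turns it into a logarithmic gap.

The rest of this section fixes the terminology. Graphs are finite, simple, and undirected, and $[n]=\{1,\ldots,n\}$. A {\it network} may have parallel edges, and each of its edges has a rational {\it length} in $[0,1]$. The length of a path or cycle in a network is the sum of the lengths of its edges. If $T$ is a spanning tree and $e$ is an edge outside of $T$, then the unique cycle in $T+e$ is a {\it fundamental cycle} of $T$.

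A spanning tree $T$ of a connected graph $G$ is a {\it tree $t$-spanner} if $d_T(u,v)\leq t\cdot d_G(u,v)$ for all vertices $u$ and $v$, and the {\it tree stretch} $\ts(G)$ is the least $t$ for which such a tree exists. It suffices to check adjacent vertices. Hence, if $G$ is not a tree, then $\ts(G)+1$ is the minimum, over all spanning trees, of the number of edges in a longest fundamental cycle. An algorithm {\it approximates $\ts$ within $\alpha(n)$} if, for every connected graph $G$ of sufficiently large order $n$, it returns a number between $\ts(G)$ and $\alpha(n)\ts(G)$.

The hypothesis ${\rm FPT}\neq{\rm W[1]}$ says that there is no computable function $f$ such that the existence of a clique of order $k$ in a graph of order $N$ can be decided in time $f(k)N^{O(1)}$. It follows from the Exponential Time Hypothesis (ETH), which says that, for some $\delta>0$, 3-SAT with $p$ variables cannot be solved in time $O(2^{\delta p})$, cf.~\cite{cy,impaza}.

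\section{Results}

All our lower bounds come from one reduction.

\begin{theorem}\label{theorem1}
There is a positive integer $c$ with the following property. Given a graph $F$ of order $N$ and integers $D\geq k\geq 3$, one can construct in time at most $\left(k^DN\right)^c$ a connected graph $G$ and a positive integer $t$ such that
\begin{enumerate}[(i)]
\item $\ts(G)\leq t$ if $F$ has a clique of order $k$, and
\item $\ts(G)>Dt$ otherwise.
\end{enumerate}
\end{theorem}

The point is that increasing the gap $D$ by one multiplies the size bound by a factor that does not depend on $N$. This yields the two results stated in the abstract. In the first, $o(\log n)$ is understood in the effective sense customary in parameterized complexity.

\begin{corollary}\label{corollary1}
Let $g$ be a computable, non-decreasing, and unbounded function on the positive integers. Unless ${\rm FPT}={\rm W[1]}$, no polynomial time algorithm approximates $\ts$ within $\frac{\log_2 n}{g(n)}$.
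\end{corollary}
\begin{proof}
Given $F$ and $k\geq 3$, apply Theorem \ref{theorem1} with $D=k+\lceil\log_kN\rceil$. Since $N\leq k^D\leq k^{k+1}N$, the construction takes time at most $\left(k^{k+1}N^2\right)^c$, and the order $n$ of $G$ satisfies
\begin{eqnarray}\label{e1}
\log_2n\leq 2cD\log_2k.
\end{eqnarray}
If $n$ exceeds a suitable computable function of $k$, then $g(n)\geq 2c\log_2k$, and the supposed algorithm has a factor of at most $D$. Its output is then at most $Dt$ if and only if $F$ has a clique of order $k$. For smaller $n$, exhaustive search determines $\ts(G)$ in time depending only on $k$. Altogether, we decide the clique problem in time $f(k)N^{O(1)}$ for some computable $f$.
\end{proof}

\begin{corollary}\label{corollary2}
Under ETH, there is some $\gamma>0$ such that, for every sufficiently small $\epsilon>0$, no algorithm with running time $O\big(n^{2^{\gamma/\epsilon}}\big)$ approximates $\ts$ within $\epsilon\log_2n$.
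\end{corollary}
\begin{proof}
Under ETH, there is some $\delta>0$ such that $3$-colorability of graphs of order $p$ cannot be decided in time $O(3^{\delta p})$ \cite{impaza}. Splitting the vertex set into $k$ parts and listing the proper colorings of each part reduces this problem to finding a clique of order $k$ in a graph of order at most $k3^{\lceil p/k\rceil}$. Hence, for every sufficiently large fixed $k$, such cliques cannot be detected in time $O(N^{\delta k})$.

Let $\gamma=\frac{1}{4c}$ and $k=\left\lfloor 2^{1/(2c\epsilon)}\right\rfloor$, and choose $D$ as in the previous proof. By (\ref{e1}), we have $\epsilon\log_2n\leq D$. Since $n=O(N^{2c})$ for fixed $k$, the supposed algorithm detects cliques of order $k$ in time $O\big(N^{2c2^{\gamma/\epsilon}}\big)$. The exponent is at most $2c\sqrt{k+1}$, which is less than $\delta k$ for small $\epsilon$.
\end{proof}

By the remark on fundamental cycles in the introduction, the same bounds hold for minimizing the longest fundamental cycle of a spanning tree, the problem studied in \cite{ga}. The number $t$ in our reduction grows polynomially with $n$, so Theorem \ref{theorem1} makes no claim about bounded stretch. It also leaves open whether the factor $O(\log n)$, which \cite{bera} yields for the smallest {\it additive} error of a spanning tree, is optimal.

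We divide the proof of Theorem \ref{theorem1} into four lemmas. The first one reduces it to the construction of the following objects.

A {\it device} of {\it span} $\ell\geq 1$ is a network $H$ with distinct vertices $u_0,\ldots,u_\ell,v_0,\ldots,v_\ell$, its {\it ports}, in which every vertex is joined by a path to one of the two {\it roots} $u_0$ and $v_0$. The network $H^+$ arises from $H$ by adding, for every $i\in[\ell]$, the edges $u_{i-1}u_i$ and $v_{i-1}v_i$ of length $1$, which we call {\it links}. A {\it coloring} of $H$ makes every vertex red or blue in such a way that all $u_i$ are red and all $v_i$ are blue. The device is
\begin{itemize}
\item {\it $\alpha$-shallow} if, for some coloring, every vertex is joined to a root by a monochromatic path in $H$ of length at most $\alpha$, and
\item {\it $\alpha$-deep} if, for every coloring, some port is not joined to a root by any monochromatic path in $H^+$ of length less than $\alpha$.
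\end{itemize}

\begin{lemma}\label{lemma1}
Let $D$ and $\beta$ be positive integers, and, for $r\in[13D]$, let $H_r$ be a device of span at most $\beta^r$. In time polynomial in $(4\beta)^D$ and the total encoding length of the devices, one can construct a connected graph $G$ and a positive integer $t$ such that
\begin{enumerate}[(i)]
\item $\ts(G)\leq t$ if $H_r$ is $\frac{1}{r^2}$-shallow for every $r$, and
\item $\ts(G)>Dt$ if $H_r$ is $r$-deep for every $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H_0$ be the device of span $1$ consisting of the two edges $u_0u_1$ and $v_0v_1$ of length $1$. It is $1$-shallow. We recursively define networks $G_{r,d}$ with two roots. For $d\leq 0$, let $G_{r,d}$ be a single edge of length $1$ between its roots. For $d>0$, take a copy of $H_r$, whose roots become the roots of $G_{r,d}$. For every $i$ from $1$ to the span of $H_r$, attach three new networks according to the following table, where attaching a network at a pair means identifying its roots with that pair.
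$$\begin{array}{c|ccc}
 & (u_{i-1},u_i) & (v_{i-1},v_i) & (u_i,v_i)\\ \hline
r=0 & G_{0,d-1} & G_{0,d-1} & G_{1,d-1}\\
r\geq 1 & G_{0,d} & G_{0,d} & G_{r+1,d-r}
\end{array}$$
In each step, $2d+\min\{r,1\}$ decreases and $r+d$ does not increase. Hence, $G_{0,13D}$ is well defined. All these networks are connected. A copy of some $G_{r,d}$ arising in the recursion is a {\it piece} of {\it type} $r$.

Let $b=4\beta$. By induction, for $d>0$, the network $G_{r,d}$ contains at most $b^{r+2d}$ pieces including itself. Indeed, their number is at most $1+3b^{2d-1}\leq b^{2d}$ for $r=0$, and at most $1+3\beta^rb^{2d}\leq b^{r+2d}$ for $r\geq 1$.

Let the network $G^*$ consist of an edge $uv$ of length $1$ and two copies of $G_{0,13D}$ attached at $(u,v)$. Let $\Lambda=3|E(G^*)|$ and $t=12\Lambda$. The graph $G$ arises from $G^*$ by replacing every edge of length $x$ with a path of $\lceil\Lambda x\rceil+2$ edges. The running time is as stated. A cycle of length $x$ in $G^*$ becomes a cycle with at least $\Lambda x$ and at most $\Lambda(x+1)$ edges. A spanning tree of $G$ misses at most one edge of each replacing path, and the paths that it contains entirely form a spanning tree of $G^*$. Every spanning tree of $G^*$ arises in this way, and the fundamental cycles of the two trees correspond to each other. Since $13D\Lambda-1>Dt$, it suffices to show that, in case (i), some spanning tree of $G^*$ has only fundamental cycles of length at most $11$, and that, in case (ii), every spanning tree of $G^*$ has a fundamental cycle of length at least $13D$.

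\medskip

\noindent (i) Shortest path trees within the two color classes yield a spanning forest of $H_r$ with two components, one containing all $u_i$ and one containing all $v_i$, in which every vertex has distance at most $1/r^2$ from its root, or at most $1$ if $r=0$. Let $T$ consist of the edge $uv$ and of these forests in all copies of the devices. Adding the forests in the order of the recursion shows that $T$ is a spanning tree of $G^*$.

The roots of a piece of type $0$ either are $u$ and $v$, or lie in the same component of one of the forests. So their distance in $T$ is at most $2$. A piece of type $r\geq 1$ is attached at two ports of the device of a piece of type $r-1$. By induction, the distance in $T$ between its roots is at most
$$4+\sum_{i=1}^{r-1}\frac{2}{i^2}<8.$$
Every edge outside of $T$ is a piece itself or lies in the device of some piece. In both cases, its ends are within distance $1$ in $T$ from the roots of that piece. Hence, its fundamental cycle has length at most $1+2+8=11$.

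\medskip

\noindent (ii) The roots of $G_{0,d}$ have distance at least $1$, and, if $d>0$, then $u_1$ and $v_1$ have distance at least $1$ from both roots. This follows by induction, because a path from $u_0$ to any other port of $H_0$ first reaches $u_1$, either along the edge $u_0u_1$ or through a copy of $G_{0,d-1}$, and similarly for $v_0$.

A {\it split forest} of $G_{r,d}$ is a spanning forest with exactly two components, each containing one root. The {\it depth} of a vertex is its distance from its root in this forest, and a pair of vertices is {\it split} if it meets both components. We claim that, for every split forest of $G_{r,d}$,
\begin{eqnarray}\label{e2}
\mbox{some edge of $G_{r,d}$ is split, and the depths of its ends sum to at least $d$.}
\end{eqnarray}
For $d\leq 0$, this is trivial, and we proceed by induction along the recursion. If a piece is attached at a split pair, then the forest restricts to a split forest of that piece. For a split edge of the piece, the depth sum in $G_{r,d}$ equals its depth sum in the piece plus the depth sum of the pair.

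If $r=0$, then one of the pairs $(u_0,u_1)$, $(u_1,v_1)$, and $(v_0,v_1)$ is split. It contains $u_1$ or $v_1$, so its depth sum is at least $1$, and (\ref{e2}) follows by induction. Now, let $r\geq 1$. If some pair $(u_{i-1},u_i)$ or $(v_{i-1},v_i)$ is split, then (\ref{e2}) follows from the copy of $G_{0,d}$ attached there. Otherwise, the two components define a coloring of $H_r$, and all pairs $(u_i,v_i)$ are split. The path in the forest from a port to its root can therefore only traverse attached pieces of type $0$. Replacing each such traversal with the corresponding link gives a monochromatic path in $H_r^+$ that is not longer. Since $H_r$ is $r$-deep, some $u_i$ or $v_i$ has depth at least $r$, and necessarily $i\geq 1$. The copy of $G_{r+1,d-r}$ attached at $(u_i,v_i)$ yields (\ref{e2}).

Finally, let $T$ be a spanning tree of $G^*$. One of the two copies of $G_{0,13D}$ does not contain the path of $T$ between $u$ and $v$, and $T$ restricts to a split forest of this copy. The fundamental cycle of the edge given by (\ref{e2}) passes through $u$ and $v$ and has length at least $13D$.
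\end{proof}

The second lemma is our tool for showing that a device is deep. It says that, in a plane graph, a few vertices cannot serve a long sequence of ports of alternating colors.

\begin{lemma}\label{lemma2}
Let $B$ be a graph embedded in a closed disc such that the vertices $z_1,\ldots,z_w$ lie on the boundary in this order. Let the vertices of $B$ be colored red and blue such that $z_i$ is red exactly for odd $i$. Let $B^+$ arise from $B$ by adding the links $z_iz_{i+2}$ for $i\in[w-2]$. Let $S\subseteq V(B)$, and let $r$ be a positive integer. If every $z_i$ is joined to $S$ by a monochromatic path in $B^+$ with at most $r$ links, then $w<256^r|S|^2$.
\end{lemma}
\begin{proof}
Write $i\sim j$ if $z_i$ and $z_j$ are joined by a monochromatic path in $B$. Equivalent indices have the same parity. By planarity, the equivalence relation is {\it non-crossing}: there are no $i<j<i'<j'$ with $i\sim i'$, $j\sim j'$, and $i\not\sim j$.

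We first show, by induction on $w$, that, for every equivalence relation on $[w]$ with these two properties, there are a tree $A$ and a walk $a_1\ldots a_w$ in $A$ that visits every vertex, traverses every edge at most twice, and satisfies $a_i=a_j$ whenever $i\sim j$. If all classes are singletons, then let $A$ be a path. Otherwise, choose $i<j$ with $i\sim j$ and $j-i$ minimum. By parity, $i+1\not\sim i$, so the class of $i+1$ lies strictly between $i$ and $j$. By minimality, it is a singleton. Delete $i+1$, merge the classes of $i$ and $i+2$, delete $i+2$, and renumber. Merging the classes of two neighboring elements creates no crossing, and the renumbering preserves parities. Take the tree and the walk for the resulting relation on $[w-2]$, and insert after $a_i$ an excursion to a new leaf and back. This completes the induction.

Let $\Gamma$ be the graph on $V(A)$ with the edges $a_ia_{i+2}$ for $a_i\neq a_{i+2}$. Call $a_i$ a {\it source} if $z_i$ is joined to $S$ by a monochromatic path in $B$. There are at most $|S|$ sources. For every vertex $x$ of $A$, fix a source $\sigma(x)$ nearest to $x$ in $\Gamma$, and let $d(x)=d_\Gamma(x,\sigma(x))$. By the hypothesis, $d(x)\leq r$. The {\it weight} of an edge $xy$ of $A$ is $d(x)+d(y)$. The edge $xy$ is {\it central} if, in $A-xy$, the source $\sigma(x)$ lies in the component of $x$ and $\sigma(y)$ lies in the component of $y$. A central edge lies on a path of $A$ that joins two sources and has at most $4r+1$ edges. Hence, there are at most $(4r+1)|S|^2$ central edges.

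Suppose that $xy$ is not central, say $\sigma(y)$ lies in the component of $x$. A shortest path in $\Gamma$ from $y$ to $\sigma(y)$ contains an edge $a_ia_{i+2}$ between the two components of $A-xy$. So the path $a_ia_{i+1}a_{i+2}$ of $A$ contains $xy$. Since the edges of $\Gamma$ stay within the partite sets of $A$, both $a_i$ and $a_{i+2}$ lie in the partite set of $y$. It follows that $a_{i+1}=x$ and $\{a_i,a_{i+2}\}=\{y,y'\}$, where $y'$ is the second vertex of the shortest path. Thus, the edge $xy'$ has smaller weight than $xy$, and the walk traverses these two edges consecutively.

As all weights are at most $2r$, every edge of $A$ is reached from a central edge in at most $2r$ steps between consecutively traversed edges. At most four such steps are possible from any edge. Therefore,
$$w\leq 2|E(A)|+1\leq 2(4r+1)|S|^2\cdot\frac{4^{2r+1}-1}{3}+1\leq 3(4r+1)16^r|S|^2<256^r|S|^2,$$
as claimed.
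\end{proof}

The third lemma turns the clique problem into a small number of tests that even a moderately large set of edges cannot pass unless there is a clique. It is a variant of the code-based construction in \cite{kali}.

Let $F$ be a graph of order $N$, let $k\geq 3$ and $R\geq 1$ be integers, and let
\begin{eqnarray}\label{e3}
K=\binom{k}{2}\quad\mbox{and}\quad M=2kR^2.
\end{eqnarray}
Let $q$ be the least prime with $q\geq M$ and $q^k\geq N$. Assign distinct polynomials of degree less than $k$ over $\mathbb{F}_q$ to the vertices of $F$, fix $M$ distinct points of $\mathbb{F}_q$, and let $h_j(x)$ be the value of the polynomial of the vertex $x$ at the $j$-th point. Let $\{a_1,b_1\},\ldots,\{a_K,b_K\}$ be the two-element subsets of $[k]$. A {\it guess} is a pair $(j,s)\in[M]\times\mathbb{F}_q^k$. For $p\in[K]$, an edge $xy$ of $F$ {\it fits} $(j,s,p)$ if
$$\big\{h_j(x),h_j(y)\big\}=\big\{s_{a_p},s_{b_p}\big\}.$$
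A set of edges {\it supports} the guess $(j,s)$ if, for every $p\in[K]$, it contains an edge that fits $(j,s,p)$.

\begin{lemma}\label{lemma3}
With the above notation, the following statements hold.
\begin{enumerate}[(i)]
\item For every $j\in[M]$, the edge set of a clique of order $k$ supports some guess $(j,s)$.
\item If $F$ has no clique of order $k$, and $E'$ is a set of at most $R$ edges of $F$, then there is some $j\in[M]$ such that $E'$ supports no guess $(j,s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a clique $\{x_1,\ldots,x_k\}$, choose $s=(h_j(x_1),\ldots,h_j(x_k))$. This proves (i). For (ii), let $W$ be the set of ends of the edges in $E'$. Two distinct polynomials agree in at most $k-1$ points, and $\binom{2R}{2}(k-1)<M$. Hence, some $h_j$ is injective on $W$. If $E'$ supported $(j,s)$, then, for every $a\in[k]$, there would be a unique $x_a\in W$ with $h_j(x_a)=s_a$. The edge of $E'$ fitting $(j,s,p)$ would have the ends $x_{a_p}$ and $x_{b_p}$. So $x_1,\ldots,x_k$ would be distinct and pairwise adjacent, which is impossible.
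\end{proof}

The last lemma contains the main construction. Its devices are large, but their span does not depend on $F$.

\begin{lemma}\label{lemma4}
Given a graph $F$ of order $N$ and integers $k\geq 3$ and $r\geq 1$, one can construct in time $\left(k^r(kr)^kN\right)^{O(1)}$ a device $H$ of span $k^{O(r)}$ that is $\frac{1}{r^2}$-shallow if $F$ has a clique of order $k$, and $r$-deep otherwise. The implicit constants are absolute.
\end{lemma}
\begin{proof}
After adding a component of order $2$, we may assume that $F$ has an edge. With $K=\binom{k}{2}$, let
$$\lambda=\frac{1}{(2K+8)r^2},\qquad m=\frac{r}{\lambda},\qquad R=m(K+1),$$
let $M$, $q$, and the guesses be as in Lemma \ref{lemma3}, and let
$$w=256^r\left(10KMR^2\right)^2.$$
An edge of length $\lambda$ is {\it long}. The device will be a chain of $m$ cells, each of which contains $M$ planar boards and one line running through them. A short red path along the line can avoid only a few of its parts, and the ports of a board can only be served through the parts that it avoids.

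\medskip

\noindent {\it The boards.} A {\it gate} is a path on $w$ vertices, ordered from left to right, whose edges have length $0$. A {\it row} is a path formed by one or more gates, in which the last vertex of each gate is joined to the first vertex of the next by a long edge. To {\it connect} a lower row to an upper row, take a new square grid with edges of length $0$, whose side has as many vertices as the larger of the two rows. For every $i$, add a long edge from the $i$-th vertex of the lower row to the $i$-th vertex of the bottom side of the grid, and a long edge from the $i$-th vertex of the upper row to the $i$-th vertex of the top side, whenever these row vertices exist.

Any gate of the lower row and any gate of the upper row are then joined through the grid by $w$ disjoint paths of length $2\lambda$, the $i$-th of which joins their $i$-th vertices. For instance, if the upper gate lies further to the right, then the $i$-th path rises to height $w+1-i$ in the grid, moves to the right, and rises to the top side.

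For $j\in[M]$, the {\it board} $B_j$ is built as follows, cf.~Figure \ref{fig1}.
\begin{itemize}
\item A single gate $Z_j$ is connected to the {\it guess row}, which has one gate for every guess $(j,s)$. This gate is {\it owned} by $(j,s)$.
\item For every guess $(j,s)$, there is a {\it tower} with rows $W_1,\ldots,W_K$ and a {\it top gate}. The gate owned by $(j,s)$, viewed as a row, is connected to $W_1$, each $W_p$ with $p<K$ is connected to $W_{p+1}$, and $W_K$ is connected to the top gate.
\item The row $W_p$ of this tower has one gate for every edge $e$ of $F$. This gate is owned by $e$ if $e$ fits $(j,s,p)$, and by a dummy symbol $*$ otherwise.
\end{itemize}
Drawing the towers side by side embeds $B_j$ in a disc with the vertices of $Z_j$ in their order on the boundary.

\begin{figure}[H]\centering
\begin{tikzpicture}[x=1cm,y=0.55cm]
\draw[line width=2.5pt] (0,0)--(0.8,0);
\draw[fill=black!10] (0,0.4) rectangle (9.4,1.2);
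\draw (0,1.6)--(7.4,1.6);
\foreach \x in {0,3.3,6.6}{
  \draw[line width=2.5pt] (\x,1.6)--+(0.8,0);
  \draw[line width=2.5pt] (\x,8)--+(0.8,0);
  \foreach \y in {2,3.6,5.2,6.8}{\draw[fill=black!10] (\x,\y) rectangle +(2.8,0.8);}
  \foreach \y in {3.2,4.8,6.4}{
    \draw (\x,\y)--+(2.8,0);
    \foreach \z in {0,1,2}{\draw[line width=2.5pt] (\x+\z,\y)--+(0.8,0);}}}
\node[left] at (-0.2,0) {$Z_j$};
\node[left] at (-0.2,1.6) {guess row};
\node[left] at (-0.2,3.2) {$W_1$};
\node[left] at (-0.2,4.8) {$W_2$};
\node[left] at (-0.2,6.4) {$W_3$};
\node[left] at (-0.2,8) {top gates};
\end{tikzpicture}
\caption{A schematic board with three towers. Thick segments are gates and shaded boxes are grids. The edges between rows and grids are omitted.}\label{fig1}
\end{figure}

\noindent {\it The cells.} A {\it cell} is a device of span $\ell=Mw/2+1$ containing disjoint boards $B_1,\ldots,B_M$. The vertices of $Z_1,\ldots,Z_M$, in their order, are the ports $u_1,v_1,u_2,v_2,\ldots,u_{\ell-1},v_{\ell-1}$. The ports $u_0$, $v_0$, $u_\ell$, and $v_\ell$ are new vertices. Add an edge $v_0v_\ell$ of length $0$. For every top gate, add long edges from its vertices in odd positions to $u_0$, and from its vertices in even positions to $v_0$.

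The edges of $F$, the guesses, and the symbol $*$ are the {\it items}. Number them from $1$ to $I$, let $y_0=u_0$ and $y_I=u_\ell$, and let $y_1,\ldots,y_{I-1}$ be new vertices. For every $i\in[I]$, use new edges of length $0$ to string all gates owned by item $i$, in any order, into a path from $y_{i-1}$ to $y_i$. This path is the {\it segment} of the item, and the segments together form the {\it line}. Unless item $i$ is $*$, also add a {\it bypass} edge $y_{i-1}y_i$. Its length is
$$\frac{\lambda}{R}\ \mbox{ if the item is an edge of $F$,}\qquad\mbox{and}\qquad\frac{\lambda}{RM}\ \mbox{ if the item is a guess.}$$
The line has length $0$, and every grid is joined to it by a long edge. Hence, every vertex of the cell is within distance $2\lambda$ of a root of the cell.

The device $H$ arises from $m$ copies of the cell by identifying the pair $(u_\ell,v_\ell)$ of each copy with the pair $(u_0,v_0)$ of the next, and concatenating the sequences of ports. As $m$, $R$, and $M$ are polynomial in $k$ and $r$, its span $m\ell$ is $k^{O(r)}$. By Bertrand's postulate, $q\leq 4MN^{1/k}$, and so $q^k\leq(kr)^{O(k)}N$. The construction takes time polynomial in $m$, $M$, $w$, $N$, and $q^k$, which gives the stated bound. Below, $u_0$, $v_0$, $u_\ell$, and $v_\ell$ refer to the cell under consideration.

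\medskip

\noindent {\it If $F$ has a clique of order $k$, then $H$ is shallow.} Select the $K$ edges of such a clique, and, by Lemma \ref{lemma3}(i), for every $j\in[M]$, one guess $(j,s)$ that they support. In each cell, take the edge $v_0v_\ell$ and the path from $u_0$ to $u_\ell$ that uses the bypasses of the selected items and the segments of all other items. This path has length
$$K\cdot\frac{\lambda}{R}+M\cdot\frac{\lambda}{RM}=\frac{\lambda}{m},$$
and it avoids all gates owned by selected items.

In the board $B_j$, the guess row and every row $W_p$ in the tower of the selected guess contain such a gate. Passing through these gates and through $K+2$ grids, we obtain $w$ disjoint paths of length $(2K+4)\lambda$, the $i$-th of which joins the $i$-th vertex of $Z_j$ to the $i$-th vertex of the top gate of that tower. Extend it by a long edge to $u_0$ if $i$ is odd, and to $v_0$ if $i$ is even.

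Over all cells, the chosen edges form two disjoint trees, one containing all ports that have to be red and one containing all ports that have to be blue. Within these trees, every vertex has distance at most $\lambda+(2K+5)\lambda$ from a root of $H$. Every other vertex is within distance $2\lambda$ of the two trees. Attach these vertices by a shortest path forest grown from the vertex set of the two trees, and color every vertex according to its tree. Since $(2K+8)\lambda=1/r^2$, the device is $\frac{1}{r^2}$-shallow.

\medskip

\noindent {\it If $F$ has no clique of order $k$, then $H$ is deep.} Assume, to the contrary, that there is a coloring for which every port is joined to a root of $H$ by a monochromatic path in $H^+$ of length less than $r$. Consecutive cells share just one red and one blue vertex. Hence, the path for the last red port decomposes into $m$ subpaths, one from $u_\ell$ to $u_0$ within each cell and its links. Fix a cell in which this red subpath $P$ has length less than $r/m=\lambda$.

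The path $P$ contains no long edge and no link. All other edges of the cell that are incident with the line are edges of the line or bypasses. So, for every item, $P$ uses either the bypass or the entire segment. Call the item, and the gates that it owns, {\it open} in the first case and {\it closed} in the second. Then
\begin{itemize}
\item all vertices of closed gates are red, and the item $*$ is closed,
\item fewer than $R$ edges of $F$ are open, and
\item fewer than $RM$ guesses are open.
\end{itemize}
By Lemma \ref{lemma3}(ii), there is some $j$ such that the open edges of $F$ support no guess $(j,s)$. This means that
\begin{eqnarray}\label{e4}
\mbox{every tower of $B_j$ has a row $W_p$ all of whose gates are closed.}
\end{eqnarray}
Call a row of $B_j$ {\it relevant} if it is the guess row or a row $W_p$ in the tower of an open guess. Let $X$ consist of the first two and the last two vertices of $Z_j$, all vertices of the closed gates in relevant rows, and both ends of every open gate in a relevant row.

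Let $B_j^+$ be $B_j$ together with the links between vertices of $Z_j$. We claim that every path in $H^+$ from $Z_j$ to a root of $H$ meets $X$, and uses only edges of $B_j^+$ until it first does so. Let $Y$ be the union of the components of $B_j-X$ that meet $Z_j$. The set $Y$ avoids the towers of closed guesses, because the gates of these guesses lie in $X$. By (\ref{e4}), it also avoids the top gates of the remaining towers. Now, an edge of $H^+$ outside of $B_j^+$ can meet $B_j$ only in a top gate, in an end of an owned gate, or in one of the first two or last two vertices of $Z_j$. None of these vertices is in $Y$. Hence, every edge of $H^+$ incident with $Y$ belongs to $B_j^+$ and has both ends in $X\cup Y$. As $Y$ contains no root, the claim follows.

If a relevant row has $f$ open gates, then its intersection with $X$ is covered by at most $3f+1$ monochromatic paths of $B_j$, namely $2f$ single vertices and at most $f+1$ red subpaths formed by consecutive closed gates. The guess row has fewer than $RM$ open gates. There are fewer than $KRM$ other relevant rows, and each has fewer than $R$ open gates, because an edge of $F$ owns at most one gate per row. Consequently, $X$ is covered by at most
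$$4+3RM+3KMR^2\leq 10KMR^2$$
monochromatic paths of $B_j$. Let $S$ contain one vertex from each of them.

Every link has length $1$. By our assumption and the claim, every vertex of $Z_j$ is therefore joined to $X$, and hence to $S$, by a monochromatic path in $B_j^+$ with fewer than $r$ links. Lemma \ref{lemma2} gives
$$w<256^r|S|^2\leq 256^r\left(10KMR^2\right)^2=w.$$
This contradiction shows that $H$ is $r$-deep.
\end{proof}

To obtain Theorem \ref{theorem1}, construct the devices of Lemma \ref{lemma4} for $r=1,\ldots,13D$, and apply Lemma \ref{lemma1} with $\beta=k^{O(1)}$. Since $3\leq k\leq D$ implies $D^k\leq k^D$, we have $k^r(kr)^k\leq k^{O(D)}$ for all these $r$. Hence, the total running time is $\left(k^DN\right)^{O(1)}$, as required.

\end{document}
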